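\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}\newcommand{\LL}{\mathbb L}\newcommand{\BB}{\mathbb B}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\diag}{\operatorname{diag}}
\newtheorem*{ThM}{Theorem (Mazur, \cite{Maz77})}
\newtheorem*{ThCT}{Theorem (Cadoret and Tamagawa, \cite{CT})}
\newtheorem*{ThB}{Theorem (Bost, \cite{Bo})}
\newtheorem*{ThR}{Theorem (Rubin, \cite{Ru}, extending \cite{CW})}
\newtheorem*{ThI}{Theorem I (Rational torsion of Picard Jacobians)}
\newtheorem*{ThII}{Theorem II (Threefolds of Picard type)}
\newtheorem*{Cor}{Corollary}\newtheorem*{Qu}{Question}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[proposition]{Definition}
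\newtheorem{notation}[proposition]{Notation}
\newtheorem*{Rem}{Remarks}

\title{Theta differentials and rational torsion\\ on Jacobians of Picard curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study rational torsion on the Jacobians of the curves $y^3=f(x)$, with $f$ a quartic over $\Q$. We prove that the part of the torsion subgroup prime to $2\cdot3\cdot5\cdot7\cdot13$ is cyclic, and that its order is a prime, the square of a prime congruent to $2$ modulo $3$, or a product of distinct such primes. In particular, no such Jacobian has a rational point of order $p^3$ for any prime $p>13$. No hypothesis is made on the reduction or the endomorphisms. We do not bound the primes themselves.
\end{abstract}

\section*{Introduction}

This paper concerns uniform bounds for torsion in a family of abelian threefolds with two moduli. We first construct morphisms from certain Picard modular surfaces to an elliptic curve with complex multiplication, with explicit expansions at the boundary. We then use them to show that these surfaces have no rational points.

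The setting is as follows. A \emph{Picard curve} over $\Q$ is the smooth projective curve of genus $3$ defined by $y^3=f(x)$, where $f\in\Q[x]$ is separable of degree $4$. We put
\[
\zeta=e^{\pi i/3},\qquad \delta=\sqrt{-3},\qquad K=\Q(\delta)\subset\C,\qquad \OO=\Z[\zeta].
\]
The Jacobian of a Picard curve has an action of $\OO$ defined over $K$.

The uniform boundedness conjecture predicts that the rational torsion of an abelian variety over $\Q$ is bounded in terms of its dimension. It is known in dimension one.

\begin{ThM}
An elliptic curve over $\Q$ has at most $16$ rational torsion points.
\end{ThM}

Merel \cite{Me} extended boundedness to all number fields. Manin \cite{Man} had earlier bounded the $p$-primary torsion for each fixed $p$, and his result holds in every family with one parameter.

\begin{ThCT}
Let $A\to S$ be an abelian scheme over a curve defined over a number field $M$, and let $p$ be a prime. The order of $A_s(M)[p^\infty]$ is bounded as $s$ runs through $S(M)$.
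\end{ThCT}

Much less is known with two parameters. Dimitrov and Ramakrishnan \cite{DR1,DR2} applied Faltings' theorem on subvarieties of abelian varieties to Picard modular surfaces. They obtained an analogue of Manin's theorem, for a fixed prime, for certain families of threefolds with imaginary quadratic multiplication. This is the closest earlier work that we know. These results leave open the following consequence of the conjecture.

\begin{Qu}
For a given family with at least two moduli, is the $p$-primary rational torsion of the fibres bounded? Is it killed by $p^e$, with $e$ independent of $p$?
\end{Qu}

We answer both parts for the family of all Picard curves over $\Q$, for every prime other than $2,3,7,13$.

\begin{ThI}
Let $J$ be the Jacobian of a Picard curve over $\Q$. The part of $J(\Q)_{\rm tors}$ prime to $2\cdot3\cdot5\cdot7\cdot13$ is cyclic, and its order is one of the following:
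\begin{enumerate}
\item a prime congruent to $1$ modulo $3$;
\item the square of a prime congruent to $2$ modulo $3$;
\item a product, possibly empty, of distinct primes congruent to $2$ modulo $3$.
\end{enumerate}
Moreover, $J(\Q)[5^\infty]$ is cyclic of order at most $5^3$.
\end{ThI}

\begin{Cor}
Let $p>13$ be a prime. Then $J(\Q)$ has no point of order $p^3$. If $p\equiv1\bmod3$, it has no point of order $pq$ for any prime $q>13$, including $q=p$.
\end{Cor}

We deduce this from a statement about abelian threefolds. A \emph{tetrahedron} is a level structure of index two at $\delta$ (Definition \ref{def:tet}). Every Picard Jacobian has a canonical one.

\begin{ThII}
Let $m\in\OO$ be neither zero nor a unit, and let $t\ge11$ be an integer. Suppose that $N=t|m|^2$ is prime to $2\cdot3\cdot7\cdot13$. If $A$ is a threefold of Picard type over $K$ with a $K$-rational tetrahedron, then $A(K)$ contains no $\OO$-submodule isomorphic to $\OO/N\OO$.
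\end{ThII}

\begin{Rem}\
\begin{enumerate}
\item Theorem I falls short of the uniform boundedness conjecture for this family. It does not exclude the three listed types of order, and it says nothing at $2,3,7,13$.
\item Both factors of $N$ are used. The factor $t$ provides differentials invariant under the complex reflections of the modular group. The factor $|m|^2$ prevents them from vanishing identically.
\item The use of a quotient of rank zero and of expansions at a cusp is Mazur's \cite{Maz78}. Holomorphic $1$-forms on ball quotients were constructed from theta series by Kazhdan \cite{Ka} and Shimura \cite{Sh}. Murty and Ramakrishnan \cite{MR} showed that the Albanese varieties of such quotients have complex multiplication. A level subgroup of index two also appears in \cite{DR2}. Here we identify the Albanese factor that we need through congruences and a theorem of Bost.
\end{enumerate}
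\end{Rem}

From now on $m$, $t$ and $N$ satisfy the hypotheses of Theorem II. Thus $|m|^2\ge19$ and $N\ge209$.

In Section \ref{s:deg} we describe a boundary chart of the moduli space, and show that a rational point must lie in it $7$-adically. In Section \ref{s:theta} we construct the differentials over $\C$. In Section \ref{s:mor} we show that they come from an elliptic curve, and find a character of rank zero. In Section \ref{s:end} we integrate them $7$-adically and prove the two theorems.

\section{Local study of a rational torsion point}\label{s:deg}

\subsection{Tetrahedra}

A \emph{threefold of Picard type} over an $\OO[1/6]$-scheme is a principally polarised abelian scheme $A$ of relative dimension $3$ with an action of $\OO$. We require the Rosati involution to induce complex conjugation, and $a\in\OO$ to act on $\operatorname{Lie}A$ with eigenvalues $a,a,\bar a$.

The group $A[\delta]$ has dimension $3$ over $\mathbb F_3$. It carries the nondegenerate symmetric pairing $(\delta x,y)\mapsto e_3(x,y)$, where $x\in A[3]$ and $e_3$ is the Weil pairing. There are four isotropic lines, and any three are independent.

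\begin{definition}\label{def:tet}
A \emph{tetrahedron} of $A$ is a set of four nonzero points of $A[\delta]$, one on each isotropic line, whose sum is zero.
\end{definition}

Geometrically there are exactly two tetrahedra, and they are opposite. Each nonzero isotropic point lies in exactly one.

\begin{lemma}\label{l:jac}
Let $J$ be the Jacobian of a Picard curve over $\Q$. Then $J_K$ is of Picard type and has a $K$-rational tetrahedron. If $n$ is prime to $6$, then $J(\Q)[n]$ is cyclic and $J(K)[n]=J(\Q)[n]\otimes_\Z\OO$.
\end{lemma}

\begin{proof}
The signature is read from the differentials $dx/y^2$, $x\,dx/y^2$, $dx/y$. Let $x_1,\dots,x_4$ be the roots of $f$. The classes $P_i=(x_i,0)-\infty$ generate $J[\delta]$, and their only relation over $\mathbb F_3$ is $\sum P_i=0$ (see \cite{Sc}). The space of ordered quadruples of distinct complex numbers is connected, so the pairing of $P_i$ and $P_j$ has the same value for all $i\ne j$. The relation then shows that each $P_i$ is isotropic. Hence $\{P_i\}$ is a Galois-stable tetrahedron.

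The endomorphism $\delta$ is invertible on $J(K)[n]$ and exchanges the two eigenspaces of $\Gal(K/\Q)$. This gives the tensor product formula. For $p\ge5$, the Weil pairing is trivial on $J(K)[p]$, since $\mu_p\not\subset K$. So $J(K)[p]$ has dimension at most $3$, and $J(\Q)[p]$ has dimension at most $1$.
\end{proof}

\begin{notation}
Let $\mathcal Y$ be the coarse moduli scheme over $\OO[1/6N]$ of triples $(A,\Delta,P)$. Here $A$ is of Picard type, $\Delta$ is a tetrahedron, and $P$ generates an isotropic submodule of $A[N]$ isomorphic to $\OO/N\OO$. It is a finite quotient of a smooth fine moduli scheme, obtained by adding a full level $3N$ structure.
\end{notation}

\subsection{A boundary chart}

\begin{notation}
Let $E$ be the elliptic curve $y^2=x^3+1$ over $\OO[1/6N]$, with $a\in\OO$ acting by $a$ on the invariant differential $\nu$. Let $L=\OO_E(0)$, rigidified at the origin, and let $\LL$ be the total space of $L^{-N}$. Sections of $L^{Nj}$ are the functions on $\LL$ that are homogeneous of degree $j$ on the fibres.
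\end{notation}

For $0\ne\alpha\in\OO$, the sum of the points of $E[\alpha]$ is fixed by $\zeta$, so it is zero. There is therefore a unique isomorphism $\alpha^*L\simeq L^{|\alpha|^2}$ of rigidified bundles. It defines a morphism $[\alpha]:\LL\to\LL$ above $\alpha$, of degree $|\alpha|^2$ on the fibres. We have $[\alpha\beta]=[\alpha][\beta]$.

In particular $\mu_6$ acts on each $L^d$, trivially on the fibre at the origin. The invariant sections have as a basis the monomials
\begin{equation}\label{e:mon}
x^iy^j,\qquad j\in\{0,1\},\quad 2i+3j\le d,\quad 2i+3j\equiv d\bmod 6 .
\end{equation}
For $d\ge2$, let $\vartheta_d^-$ and $\vartheta_d^+$ be those with $2i+3j$ smallest and largest. The section $\vartheta^+_d$ does not vanish at the origin.

A \emph{chart} is a ring $R=R_0[[Q]]$, where $\Spec R_0$ is an affine open subset of $E$ on which $L$ is trivialised, and $Q$ is the fibre coordinate of $\LL$. We fix an embedding $K\subset\Q_7$ and normalise the valuation by $v(7)=1$. For $\xi\in\LL(\overline\Q_7)$, we write $v(\xi)$ for the valuation of $Q(\xi)$ in a chart containing the reduction of its base point.

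We use the theory of degenerations \cite[Chapters II and III]{FC}. Over a complete normal base, a degenerating principally polarised abelian variety $A$ with split toric part corresponds, functorially, to a polarised $1$-motive $[X\to G]$. Here $G$ is an extension of a principally polarised abelian scheme $B$ by the torus $T$ with character group $X$. The $1$-motive is given by a homomorphism $c:X\to B$ and a symmetric bimultiplicative trivialisation $b$ of $(c\times c)^*\mathcal P^{-1}$ on the generic fibre, subject to a positivity condition; $\mathcal P$ is the Poincar\'e bundle. One has
\[
T[N]\subset G[N]=T[N]^\perp\subset A[N],\qquad A[N]/G[N]=X/NX .
\]

\begin{proposition}\label{p:chart}
For each chart there is a triple over $R[1/Q]$, and so a morphism $\kappa:\Spec R[1/Q]\to\mathcal Y$. These are compatible with changes of chart and have the following properties.
\begin{enumerate}
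\item Let $(A,\Delta,P)$ be a triple over $\overline\Q_7$ with $X\ne0$, such that $P$ generates $X/NX$. After multiplication of $P$ by a unit of $\OO/N\OO$, it is the fibre at a point $\xi\in\LL(\overline\Q_7)$ with $0<v(\xi)<\infty$.
\item Two such points have isomorphic fibres only if they differ by $[u]$ with $u\in\mu_6$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $A$ is of Picard type and $X\neq0$. Then $X$ is an $\OO$-module of rank one, and $\operatorname{Lie}T$ has signature $(1,1)$. So geometrically we may take $X=\OO$ and $B=E$. Compatibility with $\OO$ means that $c$ is linear and that $b(a\alpha,\beta)=b(\alpha,\bar a\beta)$.

A point $P\in A[N]$ above $1\in X/NX$ is an $N$-th root in $G$ of the image of $1\in X$. It consists of a point $z_0$ of $E$ with $Nz_0=c(1)$ and an $N$-th root $b_0(1,\cdot)$ of $b(1,\cdot)$. Put $b_0(\alpha,\beta)=b_0(1,\bar\alpha\beta)$; this trivialises $(\alpha z_0,\beta z_0)^*\mathcal P^{-N}$. The Weil pairing of $\alpha P$ and $\beta P$ is $b_0(\alpha,\beta)/b_0(\beta,\alpha)$, up to inversion. So $\OO P$ is isotropic exactly when $b_0$ is symmetric.

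As $\bar\zeta=1-\zeta$, symmetry amounts to $b_0(1,1)=b_0(1,\zeta)^2$. All the data are therefore determined by $z_0$ and the arbitrary nonzero element
\[
\xi=b_0(1,\zeta)\in(z_0,\zeta z_0)^*\mathcal P^{-N}=z_0^*L^{-N}.
\]
The last equality holds because $|1+\zeta|^2-2=1$. Positivity says that $\xi$ vanishes along the degenerate locus.

The tautological point $\xi$ gives $(A,P)$ over $R[1/Q]$. The subgroup $T[\delta]$ is an isotropic line, and it is constant because $\mu_3\subset K$. We fix a generator and take for $\Delta$ the tetrahedron containing it. For (1), choose the sign of the identification $X\simeq\OO$ to match $\Delta$, and rescale $P$. For (2), an isomorphism of triples acts on $X$ by a unit congruent to $1$ modulo $N$, hence trivially, and on $E$ by some $u\in\mu_6$.
\end{proof}

\subsection{Reduction at a place above $7$}

\begin{proposition}\label{p:seven}
Let $(A,\Delta)$ be defined over $K$, and let $P\in A(K)$ satisfy $\OO P\simeq\OO/N\OO$. After multiplication of $P$ by a unit, $(A,\Delta,P)$ is over $\overline\Q_7$ the fibre at a point $\xi$ with $1/3\le v(\xi)<\infty$.
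\end{proposition}

\begin{proof}
Weil pairings of $K$-rational points of order prime to $6$ are trivial. In particular $\OO P$ is isotropic.

If $A$ had potentially good reduction over $\Q_7$, it would have good reduction over a totally ramified extension \cite[\S2]{ST}. Then $N^2\le(1+\sqrt7)^6<49^2$, which is false. So $X\neq0$.

The filtration of $A[N]$ is stable under $\Gal(\overline\Q_7/\Q_7)$. A fixed lift of Frobenius acts on $T[N]$ by $7u$ with $u\in\mu_6$. It acts on $G[N]/T[N]$ by an element $\varpi\in\OO$ of norm $7$, since $B$ is a twist of $E$. We have
\[
|\varpi-1|^2\in\{3,4,7,9,12,13\},\qquad |7u-1|^2\in\{36,43,57,64\}.
\]
Suppose that $P$ does not generate $X/NX$. Then $(\OO P)[\mathfrak p]\subset G$ for a prime $\mathfrak p$ above some $p\mid N$. The first list forces $(\OO P)[\mathfrak p]=T[\mathfrak p]$. So $\mathfrak p\mid7u-1$, and $p$ is one of the split primes $19,43$. By isotropy $(\OO P)[\bar{\mathfrak p}]$ also lies in $G$, and the same argument gives $\bar{\mathfrak p}\mid7u-1$. Then $p^2$ divides $|7u-1|^2$, which is impossible. Proposition \ref{p:chart} now provides $\xi$.

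By part (2) of that proposition, the Galois conjugates of $\xi$ lie in its $\mu_6$-orbit. So the invariant monomials \eqref{e:mon}, for $d=2N$ and $d=3N$, take values in $\Q_7$ at $\xi$. In characteristic $7$, the common zeros of $\vartheta_{2N}^\pm$ satisfy $x=0$, and those of $\vartheta_{3N}^\pm$ satisfy $y=0$. These loci are disjoint. Hence $2v(\xi)$ or $3v(\xi)$ is an integer.
\end{proof}

\section{Theta differentials}\label{s:theta}

\subsection{The unitary group}

\begin{notation}
Let $\Lambda=\OO^3$, with basis $e_1,e_2,e_3$ and hermitian form
\[
h(v,v')=v_1\bar v_3'+v_2\bar v'_2+v_3\bar v'_1 .
\]
Let $U$ be its unitary group and $U(N)$ the principal congruence subgroup. The pairing $h\bmod\delta$ defines two tetrahedra in $\Lambda/\delta\Lambda$. Let $U^+$ be their stabiliser; it has index two and does not contain $-1$. Put
\[
\Gamma=\{g\in U^+: ge_3\equiv e_3\bmod N\}.
\]
Let $r=\diag(1,\zeta,1)$, and let $S$ exchange $e_1$ and $e_3$ and fix $e_2$. For $b,\rho\in\OO$ with $\rho+\bar\rho=-|b|^2$, put
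\[
n(b,\rho)v=(v_1-\bar bv_2+\rho v_3,\ v_2+bv_3,\ v_3).
\]
\end{notation}

An element of $U$ that fixes $e_1$ or $e_3$ lies in $U^+$. The generators in the next lemma are classical (see \cite{FP}).

\begin{lemma}\label{l:group}\
\begin{enumerate}
\item The group $U$ is generated by $S$, the $n(b,\rho)$ and its diagonal elements.
\item Every character of $U$ is trivial on $U^+\cap U(N)$.
\item The group $\Gamma$ is generated by $U^+\cap U(N)$, $r$ and the $Sn(b,\rho)S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v$ be primitive and isotropic, with $v_3\ne0$. Applying some $n(b,\rho)$, we may assume that $|v_2/v_3|^2\le1/3$ and $|\operatorname{Im}(v_1/v_3)|\le\sqrt3/2$. Isotropy gives $|v_1/v_3|^2\le1/36+3/4<1$, so $S$ decreases $|v_3|$. By descent we move $v$ into $\OO e_1$. The stabiliser of that line is generated by the $n(b,\rho)$ and the diagonal elements.

(2) Let $H\subset U^+$ be the normal closure of $r$ in $U$. We have $rn(b,\rho)r^{-1}=n(\zeta b,\rho)$, and $\zeta-1$ is a unit. So $H$ contains an element $n(b,\ast)$ for every $b$. The commutator of $n(1,\ast)$ and $n(\zeta,\ast)$ is $n(0,\pm\delta)$, so $H$ contains every $n(b,\rho)$.

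For either primitive cube root of unity $\rho$, the element $n(-\bar\rho,\rho)\,S\,n(1,\rho)$ sends $e_3$ to $\rho e_3$. Hence $S$ is congruent modulo $H$ to both scalars $\rho$. It follows that $U/H$ is generated by $-1$, so $H=U^+$. A character of $U$ agrees on $r$, and therefore on $U^+$, with a power of the determinant. The determinant is trivial on $U(N)$.

(3) Let $g\in\Gamma$. Multiplying by a power of $r$, we may assume that $\det g=1$. Modulo $N$, it is then unipotent of the form $Sn(b,\rho)S$, with $\rho+\bar\rho\equiv-|b|^2$. The pair $(b,\rho)$ lifts to an exact solution in $\OO$, because the trace $\OO\to\Z$ is surjective.
\end{proof}

\subsection{Theta series}

\begin{notation}
Put $k=2\pi/\sqrt3$, so that $k\delta=2\pi i$. For odd $d>0$, let $\Theta_d$ be the space of entire functions satisfying
\[
\vartheta(x+\beta)=(-1)^{|\beta|^2}e^{dk\bar\beta(x+\beta/2)}\vartheta(x)\qquad(\beta\in\OO).
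\]
An $\OO$-linear isomorphism $\C/\OO\simeq E(\C)$ identifies $\Theta_d$ with the sections of $L^d$, the rigidification corresponding to evaluation at $0$. Let $W$ be the space of families $\theta=(\theta_\alpha)_{\alpha\in\OO/N\OO}$ of elements of $\Theta_N$. It has dimension $N^3$.
\end{notation}

Let $\BB$ be the set of $\tau=(z,w)\in\C^2$ with $2\operatorname{Re}w+|z|^2<0$, and put $\mathbf p(\tau)=(w,z,1)$. The group $U$ acts on $\BB$ by $g\,\mathbf p(\tau)=j(g,\tau)\,\mathbf p(g\tau)$. Define
\[
\iota_\tau(v)=(v_1-wv_3,\ v_2-zv_3,\ \bar v_1+z\bar v_2+w\bar v_3).
\]
The torus $A_\tau=\C^3/\iota_\tau(\Lambda)$ is a threefold of Picard type, with Riemann form $\pm\Tr(h/\delta)$. An element $g\in U$ induces a $\C$-linear map $u\mapsto gu$ that sends $\iota_\tau(v)$ to $\iota_{g\tau}(gv)$. On the first two coordinates it is the map $\C^3/\C\mathbf p(\tau)\to\C^3/\C\mathbf p(g\tau)$ induced by $g$. On the third it is multiplication by $j(g,\tau)^{-1}$.

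For $\theta\in W$, put
\[
\varphi_\theta(u;\tau)=\sum_{\alpha\in\OO}e^{k(\bar\alpha u_1-\alpha u_3)}\,\theta_\alpha(u_2+\alpha z/N)\,e^{k|\alpha|^2w/N}.
\]
The series converges because $\theta_\alpha(x)=O(e^{Nk|x|^2/2})$. For $v\in\Lambda\otimes\mathbb R$, define
\[
\ell_v(u)=Nk(\bar v_3u_1+\bar v_2u_2-v_3u_3),\qquad
(V_v\varphi)(u)=e^{-\ell_v(u+\iota_\tau(v)/2)}\varphi(u+\iota_\tau(v)).
\]
Then $V_vV_{v'}=e^{\pm\pi iN\Tr(h(v,v')/\delta)}V_{v+v'}$. For $a\in\OO$, the operators attached to $ae_1/N$, $ae_2/N$ and $ae_3/N$ replace $\theta_\alpha(x)$ by
\begin{equation}\label{e:heis}
e^{k(\bar\alpha a-\alpha\bar a)/N}\theta_\alpha(x),\qquad
e^{-k\bar a(x+a/2N)}\theta_\alpha(x+a/N),\qquad
\theta_{\alpha+a}(x)
\end{equation}
respectively. In particular
\begin{equation}\label{e:per}
V_v\varphi_\theta=(-1)^{h(v,v)}\varphi_\theta\qquad(v\in\Lambda).
\end{equation}
For each $\tau$, the $\varphi_\theta(\cdot\,;\tau)$ are thus all the sections of a line bundle on $A_\tau$ whose class is $N$ times the polarisation. As $N$ is odd, the $V_v$ with $v\in2N^{-1}\Lambda$ generate its theta group up to scalars. They therefore act irreducibly on $W$.

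\begin{proposition}\label{p:trans}
There is a linear right action of $U$ on $W$ such that
\begin{equation}\label{e:trans}
\varphi_\theta(gu;g\tau)=j(g,\tau)\,e^{q_{g,\tau}(u)}\,\varphi_{\theta|g}(u;\tau),
\end{equation}
where $q_{g,\tau}$ is a quadratic form independent of $\theta$. The subgroup $U^+\cap U(N)$ acts trivially.
\end{proposition}

\begin{proof}
Suppose that \eqref{e:trans} holds for some $g$. Comparing both sides under \eqref{e:per} gives
\begin{equation}\label{e:q}
\ell_{gv}(gu)=\ell_v(u)+2q_{g,\tau}(\iota_\tau(v),u)
\end{equation}
for $v\in\Lambda$, and so for all real $v$. Hence $q_{g,\tau}$ and $\theta|g$ are unique. It is then enough to prove \eqref{e:trans} for the generators of Lemma \ref{l:group}.

For $g=\diag(a,b,a)$ and for $g=n(b,\rho)$, substitution gives \eqref{e:trans} with $q=0$ and, respectively,
\begin{equation}\label{e:unip}
(\theta|g)_\alpha(x)=a^{-1}\theta_{a\alpha}(bx),\qquad
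(\theta|g)_\alpha(x)=e^{k\rho|\alpha|^2/N-k\overline{\alpha b}\,x}\,\theta_\alpha(x+\alpha b/N).
\end{equation}
In the second case $\ell_{gv}(gu)=\ell_v(u)$. So \eqref{e:per} is preserved, and the new family does lie in $W$.

For $g=S$ we have $j=w$, $S\tau=(z/w,1/w)$ and $Su=(-u_1/w,\,u_2-zu_1/w,\,u_3/w)$. We apply Poisson summation on each class of $\alpha$ modulo $N$. The Fourier transforms are given by
\[
\int_\C e^{-A|\alpha|^2+B\bar\alpha}f(\alpha)\,d\mathrm{vol}(\alpha)=\frac\pi A\,f(B/A),
\]
with $f$ entire and $A=-kw/N$. Since $N\OO$ has covolume $N^2\pi/k$, we obtain
\begin{equation}\label{e:poisson}
\varphi_\theta(u;\tau)=-w^{-1}e^{Nku_1u_3/w}\varphi_{\hat\theta}(Su;S\tau),\qquad
\hat\theta_\beta=\frac1N\sum_{\alpha\bmod N}e^{k(\bar\alpha\beta-\alpha\bar\beta)/N}\theta_\alpha .
\end{equation}
This proves the first assertion.

By \eqref{e:q}, the action of $g$ intertwines $V_{gv}$ and $V_v$. If $g\in U(N)$ and $v\in2N^{-1}\Lambda$, then $gv-v\in2\Lambda$, so $V_{gv}=V_v$ on $W$. By Schur's lemma $g$ acts by a scalar $\lambda(g)$.

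The central element $-1$ splits $W$ into eigenspaces $W^+$ and $W^-$. By \eqref{e:unip}, its trace is, up to sign, that of $x\mapsto-x$ on $\Theta_N$. This is $\pm1$, since $N$ is odd. So the character $\det(g|W^+)/\det(g|W^-)$ of $U$ restricts to $\lambda^{\pm1}$ on $U(N)$. We conclude by Lemma \ref{l:group}(2).
\end{proof}

\subsection{Invariant differentials}

To $\theta\in W$ we attach the holomorphic $1$-form
\begin{equation}\label{e:form}
\begin{aligned}
\Omega_\theta&=\frac{\partial\varphi_\theta}{\partial u_1}(0;\tau)\,dw+\frac{\partial\varphi_\theta}{\partial u_2}(0;\tau)\,dz\\
&=\theta_0'(0)\,dz+N\,d\sum_{\alpha\ne0}\alpha^{-1}\theta_\alpha(\alpha z/N)\,e^{k|\alpha|^2w/N}.
\end{aligned}
\end{equation}
We have $g\,d\mathbf p(\tau)\equiv j(g,\tau)\,d\mathbf p(g\tau)$ modulo $\mathbf p(g\tau)$. Differentiating \eqref{e:trans} at $u=0$ therefore gives $g^*\Omega_\theta=\Omega_{\theta|g}$.

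\begin{proposition}\label{p:inv}
Let $\vartheta\in\Theta_t$ satisfy $\vartheta(\zeta x)=\vartheta(x)$, and let $a\in(\OO/m\OO)^\times$. Put
\[
\Phi_a=\sum_{\alpha\equiv a\bmod m}\alpha^{-1}\,\vartheta(\alpha\bar mz/N)\,e^{k|\alpha|^2w/N}.
\]
Then $d\Phi_a$ is invariant under $\Gamma$, and defines a regular $1$-form on every smooth projective model of $\Gamma\backslash\BB$.
\end{proposition}

\begin{proof}
Let $\theta_\alpha(x)=\vartheta(\bar mx)$ if $\alpha\equiv a\bmod m$, and $\theta_\alpha=0$ otherwise. Then $\theta\in W$ and $\Omega_\theta=N\,d\Phi_a$. We check the generators of $\Gamma$. Invariance under $U^+\cap U(N)$ is Proposition \ref{p:trans}. The element $r$ sends $(z,w)$ to $(\zeta z,w)$, so it fixes $\Phi_a$.

For the elements $Sn(b,\rho)S$, it suffices by \eqref{e:poisson} to show that $n(b,\rho)$ fixes $\hat\theta$. Since $\theta_\alpha$ depends only on $\alpha\bmod m$, we have $\hat\theta_\beta=0$ unless $\beta=tm\gamma$ with $\gamma\in\OO$. In that case $\hat\theta_\beta(x)$ is a multiple of $\vartheta(\bar mx)$. By the functional equation of $\vartheta$ for the period $\gamma b$, the second formula in \eqref{e:unip} multiplies it by
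\[
(-1)^{|\gamma b|^2}\,e^{kt|\gamma|^2(\rho-\bar\rho)/2}.
\]
This equals $1$, because $(\rho-\bar\rho)/\delta\equiv\rho+\bar\rho\equiv|b|^2\bmod2$.

The proof of Lemma \ref{l:group}(1) shows that all cusps are equivalent under $U$. So at every cusp our form has an expansion of the shape \eqref{e:form}. Such an expansion is holomorphic in $z$ and $e^{kw/3N}$, which are local coordinates on the smooth toroidal compactification of $U(3N)\backslash\BB$. Finally, a regular $1$-form invariant under a finite group descends to any resolution of the quotient.
\end{proof}

\section{Morphisms to an elliptic curve}\label{s:mor}

\begin{notation}
In this section $\vartheta$ is one of the monomials \eqref{e:mon} for $d=t$. The section $\bar m^*\vartheta$ of $L^N$ is a $\mu_6$-invariant function $s$ on $\LL$, linear on the fibres. For $a\in(\OO/m\OO)^\times$ we also write $\Phi_a$ for the formal series
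\[
\Phi_a=\sum_{\alpha\equiv a\bmod m}\alpha^{-1}[\alpha]^*s .
\]
Let $\psi$ be the Hecke character of $E/K$, and let $F=K(E[m])$. As $m$ is prime to $6$, the action on $E[m]$ identifies $\Gal(F/K)$ with $(\OO/m\OO)^\times$ \cite[II.1]{dS}. We write $\sigma_a$ for the element corresponding to $a$. The Frobenius element at $\mathfrak l\nmid6m$ is $\sigma_{\psi(\mathfrak l)}$.
\end{notation}

\subsection{Field of definition of the differentials}

\begin{proposition}\label{p:rat}
In characteristic zero, $\kappa$ dominates a geometrically integral component $Y$ of $\mathcal Y_K$. On a smooth projective model $\widetilde Y$ of $Y$ there are regular $1$-forms $\omega_a$, defined over $K$, with $\kappa^*\omega_a=d\Phi_a$.
\end{proposition}

\begin{proof}
Equip $A_\tau$ with the point $P=\iota_\tau(e_3/N)$. It is the analytic quotient of a $1$-motive with $X=\OO e_3$ and $G=\C^3/\iota_\tau(\OO e_1+\OO e_2)$. The coordinate $u_2$ maps $G$ onto $\C/\OO$, and sends $P$ to $z_0=-z/N$.

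We claim that the parameter $\xi$ of this $1$-motive is the point $(-z/N,e^{kw/N})$ of $\LL(\C)$, written in the trivialisation dual to that of $\Theta_N$. Both points depend holomorphically on $\tau$ and are invariant under the $n(b,\rho)$ that lie in $U(N)$. Both are multiplied by $e^{kc/N}$ when $w$ is replaced by $w+c$. Their ratio is thus a holomorphic function on $E(\C)$, so it is constant. At $z=0$ the extension $G$ splits, and the character $e^{k(\bar\zeta u_1-\zeta u_3)}$ has value $e^{-kw/N}$ at $P$. The constant is therefore $1$.

As $\vartheta$ is even, the two meanings of $\Phi_a$ agree. Moreover, pullback by $\kappa$ over $\C$ is given by Fourier--Jacobi expansion on $\BB$; this is the comparison of algebraic and analytic boundary charts \cite{La}. So $\kappa$ dominates the component $\Gamma\backslash\BB$, and $\kappa^*$ is injective on its differentials. This component is defined over $K$, because $K$ is algebraically closed in the fraction field of $R$.

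Proposition \ref{p:inv} gives $\omega_a$ over $\C$. Its expansion $d\Phi_a$ is fixed by $\operatorname{Aut}(\C/K)$, so $\omega_a$ is fixed too.
\end{proof}

\subsection{Congruences and algebraicity}

We write $\mathcal C$ for the Cartier operator.

\begin{proposition}\label{p:cartier}
For almost all primes $\mathfrak l$ of $K$, the following hold modulo $\mathfrak l$, with $\varpi=\psi(\mathfrak l)$.
\begin{enumerate}
\item If $\mathfrak l$ is split over $\Q$, then $\mathcal C\omega_a=\bar\varpi\,\omega_{a/\varpi}$ and $\mathcal C\nu=\bar\varpi\nu$.
\item If $\mathfrak l$ is inert, then $\mathcal C\omega_a=0$ and $\mathcal C\nu=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose \'etale coordinates on an open subset of $Y$. The Jacobian determinant of their pullbacks to a chart is nonzero, and remains so modulo almost all $\mathfrak l$. For these primes, $\kappa^*$ is injective on differentials and commutes with $\mathcal C$. We may therefore compute with the series $d\Phi_a$.

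Let $\ell$ be the residue characteristic. The endomorphism $\varpi$ reduces to the Frobenius morphism of $E$ over $\OO/\mathfrak l$. By uniqueness of rigidified isomorphisms, $[\varpi]$ reduces to the Frobenius morphism of $\LL$. So $D=\varpi^{-1}[\varpi]^*$ preserves $\mathfrak l$-integral $1$-forms.

In the split case $D=\bar\varpi\,\ell^{-1}[\varpi]^*$, and $\ell^{-1}[\varpi]^*$ induces the inverse Cartier operator. Thus $\mathcal CD\eta=\bar\varpi\eta$. In the inert case $[\varpi]^*f=f^{\ell^2}+\ell f'$ for each function $f$. Then $D(f_1\,df)$ is congruent to a constant multiple of $f_1^{\ell^2}df'$, which is exact. Thus $\mathcal CD\eta=0$.

Now $D\nu=\nu$. Separating the indices divisible by $\varpi$, we also get
\[
d\Phi_a=d\Big(\sum_{\alpha\equiv a,\ \varpi\nmid\alpha}\alpha^{-1}[\alpha]^*s\Big)+D\,d\Phi_{a/\varpi}.
\]
The series in parentheses is $\mathfrak l$-integral. By induction on the degree in $Q$, all the $d\Phi_a$ are integral. Applying $\mathcal C$ kills the first term and gives the result.
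\end{proof}

\begin{ThB}
Let $\mathcal G$ be an algebraic group over a number field, and $\mathfrak h$ a Lie subalgebra of $\operatorname{Lie}\mathcal G$. Suppose that for almost all primes, of residue characteristic $\ell$, the reduction of $\mathfrak h$ is stable under $\ell$-th powers. Then $\mathfrak h$ is the Lie algebra of an algebraic subgroup.
\end{ThB}

\begin{proposition}\label{p:mor}
For $c\in F$, put $\eta_c=\sum_a\sigma_a(c)\,\omega_a$. There are an integer $e>0$ and a morphism $f:Y_F\to E_F$ with $f^*\nu=e\eta_c$.
\end{proposition}

\begin{proof}
At almost every prime of $F$ above a split prime $\mathfrak l$, we have $\sigma_a(c)^{1/\ell}\equiv\sigma_{a/\varpi}(c)$. Proposition \ref{p:cartier} then gives $\mathcal C\eta_c=\bar\varpi\eta_c$. Above inert primes it gives $\mathcal C\eta_c=0$.

View $\eta_c-\nu$ as an invariant form on $\operatorname{Alb}(\widetilde Y)_F\times E_F$. It spans a line stable under $\mathcal C$ at almost all primes. On invariant forms $\mathcal C$ is dual to the $\ell$-th power map, so Bost's theorem applies to the kernel of $\eta_c-\nu$. We obtain an abelian subvariety whose projection to the Albanese variety is an isogeny. This gives a morphism $\widetilde Y_F\to E_F$ that pulls $\nu$ back to a positive integer multiple of $\eta_c$.

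The resulting rational map on $Y_F$ is a morphism. Indeed it extends over the smooth fine moduli scheme, since its target is an abelian variety, and it descends to the quotient.
\end{proof}

\subsection{A character of rank zero}

We regard a character of $(\OO/m\OO)^\times$ as a character of $\Gal(F/K)$, and also as a function on $\OO$, zero on the elements not prime to $m$.

\begin{ThR}
Let $\chi$ be a character of $\Gal(F/K)$. If $L(\bar\psi\chi,1)\neq0$, the $\chi$-eigenspace of $E(F)\otimes_\OO\C$ is zero.
\end{ThR}

\begin{proposition}\label{p:chi}
There is a character $\chi$ of $(\OO/m\OO)^\times$ with $\chi(u)=u$ for all $u\in\mu_6$, such that the $\chi$-eigenspace of $E(F)\otimes_\OO\C$ is zero.
\end{proposition}

\begin{proof}
The group $\mu_6$ injects into $(\OO/m\OO)^\times$, so characters with the first property exist. For any of them, $\chi(\alpha)\bar\alpha$ depends only on the ideal $\alpha\OO$. Hence $L(\bar\psi\chi,\sigma)$ equals $\frac16\sum_{\alpha\neq0}\chi(\alpha)\bar\alpha|\alpha|^{-2\sigma}$, up to finitely many Euler factors that are finite and nonzero at $\sigma=1$.

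The average of these series over $\chi$ is $\sum_{\alpha\equiv1\bmod m}\bar\alpha|\alpha|^{-2\sigma}$. By Kronecker's formula \cite[Chapter VIII]{We}, its value at $\sigma=1$ is $x(Z(x)-k\bar x)$. Here $x=1/m$, and $Z$ is the Weierstrass zeta function of $\OO$. Grouping the terms of $Z$ into $\mu_6$-orbits, we find that this value is
\[
1-k|x|^2+\sum_{0\ne\beta\in\OO}\frac{x^6}{x^6-\beta^6}.
\]
We have $|x|^2\le1/19$ and $\sum|\beta|^{-6}<7$. The last two terms therefore have absolute values below $0.2$ and $0.01$. So the average is nonzero, and Rubin's theorem applies to some $\chi$.
\end{proof}

\section{Absence of rational points}\label{s:end}

We fix a character $\chi$ as in Proposition \ref{p:chi}, and an embedding $\overline\Q\subset\overline\Q_7$ that extends $K\subset\Q_7$. For an invariant monomial $\vartheta$ of $L^t$, with associated function $s$, and for $v(\xi)>0$, put
\[
\Sigma_\vartheta(\xi)=\sum_a\chi(a)\Phi_a(\xi)=\sum_{\alpha\ne0}\chi(\alpha)\,\alpha^{-1}s([\alpha]\xi).
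\]
Let $z_0$ be the base point of $\xi$, and put $z_1=\bar mz_0$. Measuring sections with the integral structure of $L$, we have
\begin{equation}\label{e:val}
v\big(s([\alpha]\xi)\big)=v\big(\vartheta(\alpha z_1)\big)+|\alpha|^2v(\xi),\qquad v(\alpha)\le\log_7|\alpha|^2 .
\end{equation}
In particular these series converge.

\subsection{Vanishing at a rational point}

\begin{proposition}\label{p:zero}
Suppose that $0<v(\xi)<\infty$ and that the fibre at $\xi$ defines a point $\mathbf x\in Y(K)$. Then $\Sigma_\vartheta(\xi)=0$ for every $\vartheta$.
\end{proposition}

\begin{proof}
Let $c\in F$, and take $f$ and $e$ as in Proposition \ref{p:mor}. Let $R=R_0[[Q]]$ be a chart containing $\xi$, with scalars extended to $\OO_F[1/6N]$. This ring is regular, so $f\circ\kappa$ extends to an $R$-point of the abelian scheme $E$ \cite[8.4, Corollary 6]{BLR}.

The $\Phi_a$ vanish along $Q=0$. So the restriction of $f\circ\kappa$ to $Q=0$ has zero differential, and is a constant point of $E(F)$. This point does not depend on the chart, and we subtract it from $f$. Then $f\circ\kappa$ lies in the formal group of $E$, with parameter in $QR$. Its formal logarithm vanishes at $Q=0$ and has differential $e\,\kappa^*\eta_c$. It therefore equals $e\sum_a\sigma_a(c)\Phi_a$.

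Put $\Psi(c)=f(\mathbf x)\otimes e^{-1}\in E(F)\otimes\Q$. Evaluation at $\xi$ gives
\begin{equation}\label{e:log}
\log_E\Psi(c)=\sum_a\sigma_a(c)\,\Phi_a(\xi),
\end{equation}
where $\log_E$ is the $7$-adic logarithm, which is $\OO$-linear.

A morphism normalised as above is determined by $f^*\nu$. So $\Psi$ is well defined and $K$-linear. It commutes with $\Gal(F/K)$, because $\mathbf x$, $\kappa$ and the $\omega_a$ are defined over $K$ and $\sigma_b(\eta_c)=\eta_{\sigma_b(c)}$.

Extend \eqref{e:log} linearly to $F\otimes_K\overline\Q_7$, and apply it to a nonzero $\chi$-eigenvector. The left side vanishes by Proposition \ref{p:chi}. The right side is a nonzero multiple of $\Sigma_\vartheta(\xi)$.
\end{proof}

\subsection{Nonvanishing near the boundary}

\begin{proposition}\label{p:nonzero}
If $1/3\le v(\xi)<\infty$, then $\Sigma_\vartheta(\xi)\ne0$ for $\vartheta=\vartheta_t^+$ or for $\vartheta=\vartheta_t^-$.
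\end{proposition}

\begin{proof}
The six units contribute $6s(\xi)$ to $\Sigma_\vartheta(\xi)$. Every other index has $|\alpha|^2\ge3$, so that $(|\alpha|^2-1)/3>\log_7|\alpha|^2$. By \eqref{e:val}, the contribution of the units strictly dominates as soon as
\begin{equation}\label{e:dom}
\vartheta(z_1)\ne0\quad\text{and}\quad v(\vartheta(\alpha z_1))\ge v(\vartheta(z_1))\ \text{ for all }\alpha\in\OO .
\end{equation}

Let $\mathcal Z$ be the set of nonzero points of $E[2]\cup E[\delta]$, which is the locus $xy=0$. As $t$ is prime to $6$, every invariant monomial vanishes on $\mathcal Z$, and $\vartheta_t^-$ is $xy$ or $x^2y$. As $t\ge11$, the section $\vartheta_t^-$ vanishes to order at least $6$ at the origin. There are three cases.

Suppose first that $z_1$ does not have the same reduction as a point of $\mathcal Z$. Then one of $\vartheta_t^\pm(z_1)$ is a unit, and \eqref{e:dom} holds.

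Suppose next that $z_1$ has the same reduction as $z_2\in\mathcal Z$, with $z_1\ne z_2$. Take $\vartheta=\vartheta_t^-$. It has a common order of vanishing $\mu\in\{1,2\}$ at the nonzero points of $\OO z_2$, in characteristics $0$ and $7$. Let $\varepsilon>0$ be the valuation of the formal parameter of $z_1-z_2$. Then $v(\vartheta(z_1))=\mu\varepsilon$. The parameter of $\alpha z_1-\alpha z_2$ has valuation at least $\varepsilon$, and $\vartheta$ vanishes to order at least $\mu$ at $\alpha z_2$. So \eqref{e:dom} holds.

Suppose finally that $z_1\in\mathcal Z$. Its annihilator is generated by some $\beta\in\{2,\delta\}$, which is prime to $m$. Take $\vartheta=\vartheta_t^+$. The terms with $\beta\nmid\alpha$ vanish, so
\[
\Sigma_\vartheta(\xi)=\chi(\beta)\,\beta^{-1}\,\Sigma_\vartheta([\beta]\xi).
\]
For the point $[\beta]\xi$, the point $z_1$ is replaced by the origin, where $\vartheta$ is a unit. The right side is nonzero by the first case.
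\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem II]
Suppose that $P\in A(K)$ generates a submodule isomorphic to $\OO/N\OO$. Multiplying $P$ by a unit keeps it $K$-rational. By Proposition \ref{p:seven}, we obtain a point of $Y(K)$ which is the fibre at some $\xi$ with $1/3\le v(\xi)<\infty$. Propositions \ref{p:zero} and \ref{p:nonzero} then contradict each other.
\end{proof}

\begin{proof}[Proof of Theorem I]
Cyclicity is Lemma \ref{l:jac}. By the same lemma and Theorem II, $J(\Q)$ has no point of order $t|m|^2$ with $t$ and $m$ as in Theorem II. Taking $m=5$ and $t=25$ gives the assertion at $5$.

Let $n$ be the order of the part of $J(\Q)_{\rm tors}$ prime to $2\cdot3\cdot5\cdot7\cdot13$. Every divisor of $n$ other than $1$ is at least $11$. If a prime $p\equiv1\bmod3$ divides $n$, write $p=|m|^2$; then $n/p$ must equal $1$. Otherwise all prime factors of $n$ are congruent to $2$ modulo $3$. If the square of one of them, $p$, divides $n$, take $m=p$; then $n/p^2$ must equal $1$. In the remaining case $n$ is squarefree.
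\end{proof}

\end{document}
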